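\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Properness and area estimates for $H$-surfaces of finite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete surface of nonzero constant mean curvature embedded in $\R^3$ is proper if and only if it has locally finite genus. In particular, such a surface is proper whenever its genus is finite, however many ends it has. We also obtain area estimates, and one-sided regular neighborhoods away from a set of small area, in which a bound on the genus replaces a bound on the curvature.

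\vspace{.3cm}
\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42

\noindent{\it Key words and phrases:} Constant mean curvature, Calabi--Yau problem, finite genus, area estimate, regular neighborhood, properly embedded.
\end{abstract}

\section{Introduction.}

In this paper we solve the embedded Calabi--Yau problem for surfaces of finite genus and nonzero constant mean curvature. By an {\it $H$-surface} we mean an injectively immersed surface in $\R^3$, not necessarily connected, whose mean curvature is a constant $H>0$. Our main result, Theorem~\ref{main}, is that {\it a complete $H$-surface $M$ with compact, possibly empty, boundary is properly embedded if and only if each point of $\R^3$ has a neighborhood in which $M$ has finite genus.} Nothing is assumed about the curvature, the injectivity radius or the ends of $M$. Some hypothesis is needed, as the disconnected examples in Section~4 of~\cite{mt} show.

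Meeks and Rosenberg~\cite{mr} proved that a complete $H$-surface of bounded second fundamental form has a one-sided regular neighborhood of fixed size, and hence is proper with at most cubical area growth. Meeks and Tinaglia~\cite{mt} extended the neighborhood and the area estimate to other ambient manifolds. They later proved curvature estimates which give properness under the hypothesis of finite topology or of positive injectivity radius~\cite{mt2,mt3}. That work builds on the theory of Colding and Minicozzi, who had settled the case of minimal surfaces of finite topology~\cite{cm}. For minimal surfaces of finite genus, Meeks, P\'erez and Ros~\cite{mpr} proved properness when there are countably many ends. See~\cite{mpt} for a survey of these results and of the related conjectures, and~\cite{amt} for recent work in $\R^4$. A bound on the genus gives no bound on the curvature, since an $H$-surface can have arbitrarily small necks. To our knowledge, the general finite genus case was open for $H>0$, even in genus zero.

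In Theorem~\ref{local} we replace the curvature bound in the regular neighborhood theorem by a genus bound. Together with properness, this shows that a complete connected $1$-surface of genus $g$ has area at most $C(R^3+\sqrt{gR^3})$ in every ball of radius $R\geq1$, where $C$ is universal (Corollary~\ref{cubic}). For closed $H$-surfaces in a flat three-torus, an area bound depending on the genus was obtained in~\cite{mt4}; our estimate makes this dependence of order $\sqrt g$ (Remark~\ref{torus}).

The proofs do not use Colding--Minicozzi theory. They start from the observation in~\cite{mt} that two $H$-graphs which lie on each other's mean convex sides cannot be very close. The sheets of a separating surface alternate in orientation, and so this observation leads to an area estimate. A surface which is not known to be proper need not separate, and the main difficulty is to deal with adjacent sheets that have the same orientation. In Sections~\ref{secflank} and~\ref{secchord} we show that a sheet with such neighbors on both sides can very rarely be continued to a point of large curvature. This yields a chord-arc estimate which improves from one scale to the next, and in the last section we deduce properness from it. The positivity of $H$ is essential, and we make no claim about minimal surfaces.

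\section{Background on the curvature scale.}\label{secback}

Let $M$ be an $H$-surface. We orient it by the unit normal $N$ in the direction of the mean curvature vector. Its second fundamental form $A$ and Gaussian curvature $K$ satisfy $|A|^2=4H^2-2K\geq 2H^2$. We write $\B(p,r)$ for open Euclidean balls, $B(x,r)$ for open intrinsic balls, and $\Sigma(x,r)$ for the component of $M\cap\B(x,r)$ containing $x$. Components, neighborhoods, separated sets and compactness in $M$ always refer to the intrinsic metric. The genus of an open subset of $M$ is the supremum of the total genera of its compact subsurfaces. The letters $C,c$ denote positive universal constants, which may change from line to line.

\begin{definition}
The {\it curvature scale} $s(x)$ of $x\in M$ is the supremum of the numbers $r$ such that $B(x,r)$ is relatively compact in $M-\partial M$ and $|A|\leq \frac1{100r}$ on $B(x,r)$.
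\end{definition}

The function $s$ is $1$-Lipschitz, $|A|\leq 1/s$ and $s<1/H$. The ball $B(x,s(x))$ is a graph with small gradient over a domain in $T_xM$. In this section all intrinsic balls and neighborhoods that occur are assumed to be relatively compact in $M-\partial M$.

The first part of the next lemma is the standard small total curvature estimate; compare~\cite{cs}.

\begin{lemma}\label{bad}
Let $Y\subset\{s\leq r\}$ and let $T$ be the $6r$-neighborhood of $Y$. Then every $6r$-separated subset of $Y$ has at most $C\int_T|A|^2$ points, and $\Area(Y)\leq Cr^2\int_T|A|^2$.
\end{lemma}

\begin{proof}
If $x\in Y$, then $|A|>\frac1{200r}$ somewhere in $B(x,2r)$. Let $y$ maximize $(3r-d_M(x,\cdot))|A|$ on $B(x,3r)$. Then $B(y,c/|A(y)|)\subset B(x,3r)$, and $|A|\leq2|A(y)|$ on this ball. Since $H\leq|A(y)|$, interior estimates for $H$-graphs give $|A|\geq|A(y)|/2$ on a concentric ball of comparable radius. Hence $\int_{B(x,3r)}|A|^2\geq c$, which proves the first statement.

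Take a maximal $6r$-separated subset of $Y$. To each of its points assign the cell consisting of the points at distance less than $6r$ for which it is a nearest point of the subset. The cells are star-shaped, cover $Y$, and overlap in a set of measure zero. The polar area density $J$ of a cell satisfies $J''=-KJ$ along each ray, so $J(u)\leq u(1+\int_0^u|K|J)$. Thus a cell has area at most $18r^2(2\pi+\int_{\rm cell}|K|)$. Now sum over the cells.
\end{proof}

We also need a weighted form of Ilmanen's local Gauss--Bonnet estimate~\cite{il}.

\begin{lemma}\label{gb}
Let $\varphi\colon M\to[0,1]$ be smooth and compactly supported in an open subset of $M-\partial M$ of genus at most $g$. Then
\[
\int|A|^2\varphi\leq 8\pi g+\int\big(4H^2\varphi+4|\nabla^2\varphi|+2|A||\nabla\varphi|\big).
\]
\end{lemma}

\begin{proof}
Let $\tau>0$ be a regular value, and suppose that $D=\{\varphi\geq\tau\}$ has $k$ boundary curves. Then $\chi(D)\geq-2g-k$, and Fenchel's theorem gives $2\pi k\leq\int_{\partial D}(|k_g|+|A|)$. By the Gauss--Bonnet formula, $-\int_DK\leq4\pi g+\int_{\partial D}(2|k_g|+|A|)$. Since $|k_g|\leq|\nabla^2\varphi|/|\nabla\varphi|$, the lemma follows by integrating in $\tau$ and using the coarea formula.
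\end{proof}

If $\varphi$ is the restriction of $\psi^2$, where $\psi\geq0$ is a function on $\R^3$, then $|\nabla^2\varphi|\leq|D^2\psi^2|+2\psi|D\psi||A|$, and the terms that are linear in $|A|$ can be absorbed. So if $\Sigma$ is an $H$-surface of genus at most $g$ which is properly embedded in $\B(p,v)$, and $0<v-u\leq1/H$, then
\begin{equation}\label{ilm}
\int_{\Sigma\cap\B(p,u)}|A|^2\leq C\Big(g+\frac{\Area(\Sigma)}{(v-u)^2}\Big).
\end{equation}

Item~2 of the next lemma is a quantitative form of the observation used to prove Lemma~3.1 in~\cite{mt}.

\begin{lemma}\label{sheets}
There exists $c_0\in(0,1)$ such that the following statements hold whenever $s(x),s(y)\geq r$ and $|x-y|\leq c_0r$.
\begin{enumerate}
\item $B(y,r)$ contains a graph through $y$, with gradient less than $1/10$, over the disk of radius $9r/10$ about $x$ in $T_xM$. We call it the {\em sheet} of $y$. Two such sheets are equal or disjoint.
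\item If $N(x)\cdot N(y)\leq0$ and $N(x)$ points toward the sheet of $y$, then $|x-y|>c_0Hr^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The disks $B(x,r)$ and $B(y,r)$ cannot cross, so the angle between $T_xM$ and $T_yM$ is at most $C(|x-y|/r)^{1/2}$. This gives the graphs. As $M$ is embedded, the set where two of them agree is open and closed.

In item~2, the height $w>0$ of the sheet of $y$ over the sheet of $x$ solves ${\rm div}(a\nabla w)=-4H$, where the matrix $a$ is uniformly elliptic and $|Da|\leq C/r$. Let $\xi_0$ be the projection of $y$. Comparison with $cH(r^2/16-|\xi-\xi_0|^2)$ gives $w(\xi_0)\geq cHr^2$. Since $w(\xi_0)\leq2|x-y|$, item~2 holds if $c_0$ is small.
\end{proof}

We say that $x$ and $y$ have the {\it same orientation} if $N(x)\cdot N(y)>0$.

\begin{definition}\label{segdef}
Let $Y\subset\{s\geq r\}$ be a Borel set with closed $r/2$-neighborhood $\widehat Y$, and let $0<\gamma\leq c_0r/100$. The {\it segments associated to} $(Y,r,\gamma)$ are
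\[
I^\pm(x)=\{x\pm uN(x)\mid 0<u\leq u_\pm(x)\},\qquad x\in Y,
\]
where $u_\pm(x)$ is the first $u\in(0,\gamma]$ for which $x\pm uN(x)$ is a point of $\widehat Y$ with the same orientation as $x$. If there is no such $u$, we set $u_\pm(x)=\gamma$. If this happens for at least one sign, we say that $x$ is {\it exposed}.
\end{definition}

\begin{lemma}\label{seg}
These segments have the following properties.
\begin{enumerate}
\item The exposed points in a Euclidean ball of radius $L\geq r$ have area at most $CL^3/\gamma$.
\item If $Z\subset M$ is a Borel set, then the points whose segments meet $Z$ have area at most $C\Area(Z)$.
\item The exposed points in a Euclidean ball of radius $\gamma/10$ lie in four intrinsic balls of radius $\gamma$. If $\gamma\leq t\leq c_0r/100$ and $s(z)\leq t$, then the points whose segments meet $B(z,6t)$ lie in four intrinsic balls of radius $20t$. All these balls can be centered in $Y$.
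\item Suppose that $\gamma\leq c_0Hr^2/100$ and $s(z)\geq r$. If $z\in I^+(x)$, or if $z\in I^-(x)$ and $x$ is not exposed, then $z$ has the same orientation as $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{sheets}, the points of $Y$ in a Euclidean ball of radius $c_0r/10$ lie on sheets that are ordered by height. Sort their segments into four classes, according to the orientation of the sheet and the sign $\pm$. The segments in one class point to the same side. Given two of them which start on different sheets, the one that starts behind cannot continue past the sheet of the other.

It follows that in each class, the segments which reach a given point of $\R^3$ start on a single sheet. The same holds for the segments which reach the ball $B(z,6t)$ in item~3, because this ball is connected and, since $s\leq7t$ on it, disjoint from the sheets. It also holds for the segments which start in a ball of radius $\gamma/10$ and are never stopped by $\widehat Y$. This proves item~3.

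Normal segments of length $\gamma$ from one sheet are disjoint, so each point of $\R^3$ lies on at most four segments. Along them, the normal exponential map has Jacobian at least $1/2$, and the nearest point projection to the sheet is $2$-Lipschitz. Items~1 and~2 now follow from the area formula.

For item~4, apply item~2 of Lemma~\ref{sheets} at the scale $r/2$, either to $x$ and $z$, or to the end point of $I^-(x)$ and $z$.
\end{proof}

An immersed two-sided surface of constant mean curvature is {\it stable} if $-\Delta-|A|^2\geq0$ on compactly supported functions. A positive Jacobi function implies stability. We will use the estimate of~\cite{rst}: on a stable surface in $\R^3$,
\begin{equation}\label{stab}
|A|(x)\leq C/r\quad\text{whenever $B(x,r)$ is relatively compact in the interior},
\end{equation}
where $C$ does not depend on the mean curvature. The next lemma is the familiar principle that two nearby disjoint pieces of bounded curvature are almost stable; compare~\cite{cm,mr}.

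\begin{lemma}\label{extremal}
There exists a universal $\Lambda\geq10$ with the following property. Call $x\in M$ {\em extremal} if $s>s(x)/2$ on $B(x,\Lambda s(x))$. If $x$ and $y$ are extremal and have the same orientation, $s(x)\leq s(y)\leq2s(x)$, and $|x-y|\leq cs(x)$, then $x$ and $y$ lie on the same sheet.
\end{lemma}

\begin{proof}
Fix $\Lambda$ and suppose that no $c$ works. We get counterexamples $x_n,y_n\in M_n$ with $s(x_n)=1$, $x_n=0$ and $y_n\to0$. After passing to a subsequence, $B(x_n,\Lambda)$ and $B(y_n,\Lambda)$ converge smoothly to pointed immersed surfaces $(S,x)$ and $(S',y)$ with the same constant mean curvature. By the maximum principle, they agree near their base points.

Let $\widetilde S\subset S\times S'$ be the component containing $(x,y)$ of the set of pairs at which the two oriented surfaces have the same germ. It projects to both factors by local isometries, and it is closed by unique continuation. Hence its closed ball of radius $\Lambda/2$ about $(x,y)$ is compact. For $n$ large, the normal separation between the two approximating surfaces is a function $u_n$ on this ball, and $u_n\to0$ smoothly. Since $M_n$ is embedded, the zero set of $u_n$ is open and closed, and so it is empty. By the Harnack inequality, a subsequence of $u_n/u_n(x,y)$ converges to a positive Jacobi function. Then \eqref{stab} gives $|A|\leq C/\Lambda$ on the ball of radius $3$ about $x$ in $S$. For $\Lambda$ large this contradicts $s(x_n)=1$.
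\end{proof}

Let $\#_\ve Y$ denote the largest cardinality of an $\ve$-separated subset of $Y$. If $Y\subset\{s\geq4\ve\}$, then $\Area(Y)\leq C\ve^2\#_\ve Y$. Once $\ve$ is given, we call $x$ an {\it anchor} if $4\ve\leq s(x)<8\ve$.

\begin{lemma}\label{descent}
There exists a universal $C_1\geq1$ with the following property. Let $Q=L/\ve\geq10$. To each $x$ with $4\ve\leq s(x)\leq L$ one can assign a path $c_x\subset\{s\geq4\ve\}$, starting at $x$ and of length at most $2\Lambda L$, so that:
\begin{enumerate}
\item For each $w\in M$, $\ \#_\ve\{x\mid c_x\text{ meets }B(w,3\ve)\}\leq Q^{C_1}$.
\item For each $p\in\R^3$, $\ \#_\ve\{x\in\B(p,L)\mid c_x\text{ does not end at an anchor}\}\leq Q^{C_1}$.
\end{enumerate}
In particular, if $Y\subset\B(p,L)\cap\{4\ve\leq s\leq L\}$ and $Y'$ is the set of anchors within distance $2\Lambda L$ of $Y$, then
\begin{equation}\label{count}
\#_\ve Y\leq Q^{C_1}(1+\#_\ve Y').
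\end{equation}
\end{lemma}

\begin{proof}
If $x$ is an anchor or is extremal, stop. Otherwise follow a shortest geodesic from $x$ to the set $\{s=s(x)/2\}$. It has length at most $\Lambda s(x)$ and lies in $\{s\geq s(x)/2\}$. Repeat this from its end point. After at most $\log_2Q$ repetitions we obtain $c_x$.

Call a move from $q$ to a point of $D_q=B(q,s(q)/10)$ a step. If $c_x$ meets $B(w,3\ve)$, then $x$ can be reached from $w$ in at most $C\log Q$ steps. The points reached in one step from $D_q$ lie in $B(q,s(q)/4)$, and so they are covered by $C$ balls of the form $D_{q'}$. Hence the set in item~1 is covered by $Q^C$ such balls. Those that meet it have radius at most $L$, so each contains at most $CQ^2$ points that are $\ve$-separated. This proves item~1.

By Lemma~\ref{extremal}, the extremal points with $r\leq s\leq2r$ in a Euclidean ball of radius $cr$ lie on at most two sheets. Summing over dyadic values of $r$, the set of extremal end points in item~2 has $\#_\ve\leq CQ^3$. Item~2 now follows from item~1, after increasing $C_1$.
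\end{proof}

\section{Area estimates and one-sided regular neighborhoods.}\label{secarea}

A connected $H$-surface which is properly embedded in an open ball separates the ball into two components. The one into which $N$ points is its {\it mean convex side}. More generally, we say that a properly embedded $H$-surface $\Sigma$ {\it bounds} the open set $\Omega$ if $\Sigma$ is the relative boundary of $\Omega$, and near each point of $\Sigma$ the set $\Omega$ is exactly the side into which $N$ points. In this section $\B_u=\B(0,u)$.

\begin{theorem}\label{local}
Let $0<H\leq1$. Suppose $\Sigma$ is an $H$-surface of genus at most $g$ which is properly embedded in $\B_1$ and bounds $\Omega$. Then:
\begin{enumerate}
\item $\Area(\Sigma\cap\B_{3/4})\leq C\big(H^{-1}+\sqrt{g/H}\big)$.
\item $\int_{\Sigma\cap\B_{3/4}}|A|^2\leq C(H^{-1}+g)$.
\item Let $0<\tau<cH$. After removing from $\Sigma\cap\B_{1/2}$ a set of area at most $C\tau H^{-1}(H^{-1}+g)$, the segments $\{x+uN(x)\mid0<u\leq\tau\}$ are pairwise disjoint and lie in $\Omega$.
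\end{enumerate}
\end{theorem}

\begin{proof}
Set $a(u)=\Area(\Sigma\cap\B_u)$, which is finite for $u<1$. Let $1/2\leq u<v<1$ and $0<\kappa\leq1/100$, and put
\[
\sigma=\kappa(v-u),\qquad Y=\Sigma\cap\B_u\cap\{s\geq\sigma\},\qquad Z=\Sigma\cap\B_{u+\sigma}\cap\{s<\sigma\}.
\]
By Lemma~\ref{bad} and \eqref{ilm}, $\Area(Z)\leq C\kappa^2(g+a(v))$.

Consider the segments associated to $(Y,\sigma,\gamma)$, where $\gamma=c_0H\sigma^2/100$. The segment $I^+(x)$ starts in $\Omega$. If it meets $\Sigma$, then its first intersection point $z$ satisfies $N(z)\cdot N(x)\leq0$, and so $z\in Z$ by item~4 of Lemma~\ref{seg}. Thus, if $I^+(x)$ misses $Z$, then it lies in $\Omega$ and $x$ is exposed. Items~1 and~2 of that lemma give
\[
a(u)\leq\frac{C}{H\kappa^2(v-u)^2}+C\kappa^2g+C\kappa^2a(v).
\]
Fix $\kappa_0\leq1/100$ so that the last coefficient is at most $1/8$ when $\kappa\leq\kappa_0$. Iterating along the radii $\frac{15}{16}-2^{-k-4}$, $k\geq0$, and using that $a(15/16)$ is finite, we get $a(7/8)\leq C/(H\kappa^2)+C\kappa^2g$. The choice $\kappa^2=\min\{\kappa_0^2,(Hg)^{-1/2}\}$ proves item~1 in the larger ball $\B_{7/8}$. Item~2 then follows from \eqref{ilm}.

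For item~3, take $u=1/2$, $v=3/4$, and choose $\sigma$ so that $\gamma=10\tau$. Remove $Z$ and the points of $Y$ whose segments meet $Z$. By item~2 and Lemmas~\ref{bad} and~\ref{seg}, the area removed is at most $C\sigma^2(H^{-1}+g)$, as required. For the remaining points, $I^+(x)$ has length $10\tau$ and lies in $\Omega$. If the initial parts of length $\tau$ of two such segments met, then they would start on different sheets, and one of the full segments would cross the sheet of the other. This is impossible.
\end{proof}

\begin{remark}\label{torus}
Theorem~\ref{local} is local, so it applies in any closed flat three-manifold. A closed embedded surface of genus $g$ and constant mean curvature $H>0$ which bounds a mean convex domain there has area at most a constant times $\sqrt{1+g}$. The constant depends only on $H$ and the manifold.
\end{remark}

\section{Sheets whose neighbors have the same orientation.}\label{secflank}

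In this section and the next, $M$ has constant mean curvature $h>0$, an integer $g\geq0$ is fixed, and {\it $h$ is sufficiently small in terms of $g$}. With $C_1$ as in Lemma~\ref{descent}, we set
\[
b=\frac1{8(C_1+10)},\qquad \ve=h^b,\qquad t=h^{1/4}=\ve^{2C_1+20}.
\]
Anchors are defined with respect to this $\ve$.

\begin{definition}
A point $x\in M$ is {\it controlled} if $\Sigma(x,1)$ is relatively compact in $M-\partial M$ and has genus at most $g$.
\end{definition}

If $x$ is controlled, then $\Sigma(x,1)$ is properly embedded in $\B(x,1)$, and Theorem~\ref{local} gives
\begin{equation}\label{loc}
\int_{\Sigma(x,1)\cap\B(x,3/4)}(1+|A|^2)\leq C/h.
\end{equation}

\begin{definition}\label{flankdef}
Let $x$ be a controlled anchor. For $y\in M\cap\B(x,1/2)$, let $\Sigma_y$ be the component of $M\cap\B(x,1/2)$ containing $y$; note that $\Sigma_y\subset\Sigma(y,1)$. A point $x'\in B(x,3\ve)$ is {\it flanked} if, for each sign, there is a controlled point $y=x'\pm vN(x')\in M$ with $0<v\leq t$ such that every point of $\Sigma_x\cup\Sigma_y$ on the closed segment $[x',y]$ has the same orientation as $x'$.
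\end{definition}

\begin{proposition}\label{flank}
If $x$ is a controlled anchor and $\ve\leq u\leq2\ve$, then some point of the circle $\partial B(x,u)$ is not flanked.
\end{proposition}

\begin{proof}
Suppose that every point of the circle is flanked. Let $\Omega_y$ be the mean convex side of $\Sigma_y$ in $\B(x,1/2)$. Transverse crossings of a separating surface alternate in sign. So each segment $[x',y]$ in Definition~\ref{flankdef} meets $\Sigma_x$ only at $x'$, and meets $\Sigma_y$ only at $y$. It follows that $\Sigma_x\neq\Sigma_y$, that $\Omega_y\subset\Omega_x$ for the plus sign, and that $\Omega_x\subset\Omega_y$ for the minus sign. By transversality, a component $\Sigma_y$ which serves for $x'$ also serves for nearby points, with segments of length at most $2t$. So we may use finitely many components for the whole circle.

\begin{assertion}\label{walls}
There are disjoint graphs $\Gamma^+$ and $\Gamma^-$ over the disk of radius $c$ in $T_xM$, with gradient at most $1/10$ and $|A|\leq C$, such that $\Gamma^\pm$ is disjoint from $\Sigma_x$ and meets each of these segments of sign $\pm$.
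\end{assertion}

\begin{proof}
Let $\Omega^+$ be the union of the domains $\Omega_y$ for the plus sign. In $\B(x,1/4)$, minimize relative perimeter minus $2h$ times volume among the sets $E$ with $\Omega^+\subset E\subset\Omega_x$. The two obstacles have smooth disjoint boundaries, which solve the Euler--Lagrange equation of this functional. By standard regularity theory and the maximum principle, $\partial E$ is a smooth, properly embedded $h$-surface in $\B(x,1/4)$, and each of its components is either contained in the boundary of an obstacle or disjoint from both boundaries. Each component minimizes with respect to variations on at least one side. As first Dirichlet eigenfunctions do not change sign, it is stable. (Barrier constructions of this kind are used in~\cite{rr}.) By \eqref{stab}, $|A|\leq C$ on $\partial E\cap\B(x,1/8)$.

Since $s(x)<8\ve$, the disk $B(x,3\ve)$ is not contained in $\partial E$, and so it is disjoint from $\overline E$. Hence $\partial E$ meets every segment $(x',y]$ of plus sign. As in Lemma~\ref{sheets}, each intersection point lies on a graph in $\partial E$ of the required size and gradient. These graphs are finite in number and ordered by height. Let $\Gamma^+$ be the one closest to $B(x,3\ve)$. It meets all the segments $(x',y]$. These segments miss $\Sigma_x$, so $\Gamma^+\subset\Omega_x$.

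The same construction between $\Omega_x$ and the intersection of the domains $\Omega_y$ for the minus sign gives $\Gamma^-$, which lies outside $\overline{\Omega_x}$.
\end{proof}

Let $S$ be the part of $\Sigma_x$ between $\Gamma^-$ and $\Gamma^+$. Consider the solid swept out between these two graphs by the normal lines through $\overline{B(x,u)}$. Its boundary meets $S$ only in $\partial B(x,u)$. Any other component of $S$ in this solid would be a closed $h$-surface of diameter less than $1$, and no such surface exists. So the part of $S$ in the solid is the single disk $\overline{B(x,u)}$.

We now show that $S$ has only one sheet on a larger disk. Fix $n=102+2\lceil2/b\rceil$. The graphs $\Gamma^\pm$ are disjoint, have bounded curvature, and come within $4t\leq\ve^2$ of each other near $x$. Hence, in $\B(x,2n\ve)$, they lie within $C\ve^2$ of a plane $\Pi$ through $x$. Dilate by $1/\ve$ about $x$, and choose coordinates with $x=0$ and $\Pi=\{x_3=0\}$. Let $D_k$ be the disk of radius $k$ in $\Pi$, and let $\mu_k$ be the area of $S$ over $D_k$. Over $D_n$ the surface $S$ is proper, has mean curvature $h\ve$, and satisfies $|x_3|\leq C\ve$. Over $D_{1/2}$ it is a single graph with bounded gradient. By \eqref{loc}, $\mu_n\leq Ch^{-2}$.

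Let $1\leq k\leq n-2$. Multiplying $\Delta x_3=2h\ve N_3$ by $x_3$ times the square of a cutoff function, we see that the integral of $|\nabla x_3|^2$ on the part of $S$ over $D_{k+1}$ is at most $C\ve^2\mu_{k+2}$. Given $\zeta\in C_c^\infty(D_{k+1})$, choose $\zeta_0\in C_c^\infty(D_{1/2})$ with the same integral. Write $\zeta-\zeta_0={\rm div}\,V$, where $V$ is a horizontal field compactly supported in $D_{k+1}$, and extend these objects to be independent of $x_3$. Since $|{\rm div}_SV-{\rm div}\,V|\leq|DV||\nabla x_3|^2$, the first variation formula gives
\begin{equation}\label{const}
\Big|\int_S\zeta-\int_S\zeta_0\Big|\leq C(\zeta)\,\ve^2\mu_{k+2}.
\end{equation}
Taking $\zeta\geq0$ with $\zeta=1$ on $D_k$, we get $\mu_k\leq C+C\ve^2\mu_{k+2}$. By the choice of $n$, iteration gives $\mu_{102}\leq C$.

If the proposition failed along a sequence $h\to0$, then \eqref{const} and the bound on $\nabla x_3$ would show that the surfaces $S$ converge as varifolds to $\Pi$, with multiplicity one, over $D_{100}$. By Allard's theorem~\cite{al} and elliptic estimates, the convergence would be smooth over $D_{50}$. This contradicts $s(x)<8\ve$.
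\end{proof}

Our first application is a crude polynomial bound, which will be improved in the next section.

\begin{corollary}\label{crude}
There exists a universal $C_2$ with the following property. Let $L\geq1$, and let $Y\subset M\cap\B(p,L)\cap\{s\leq L\}$ be a Borel set. Suppose that all points within distance $(2\Lambda+1)L$ of $\bigcup_{x\in Y}\Sigma(x,1)$ are controlled. Then $\int_Y(1+|A|^2)\leq(L/h)^{C_2}$.
\end{corollary}

\begin{proof}
Let $Y'$ be the set of anchors within distance $2\Lambda L$ of $\bigcup_{x\in Y}\Sigma(x,1)$. We claim that the points of $Y'$ in a Euclidean ball of radius $h^{10}$ lie on at most four sheets.

Otherwise there are three of them, $x_1,x_2,x_3$, with the same orientation and on distinct sheets, listed in order of height. By the Harnack inequality, the two outer sheets stay within $Ch^{10}$ of the middle one along $\overline{B(x_2,2\ve)}$. By \eqref{loc} and Lemma~\ref{bad}, the points with $s\leq h^3$ in the three sets $\Sigma(x_i,1)\cap\B(x_i,1/2)$ are covered by $C/h$ balls of radius $6h^3$. Since $Ch^2<\ve$, there exists $u\in[\ve,2\ve]$ such that the normal segments from $\partial B(x_2,u)$ to the outer sheets miss these balls. Every point of the three surfaces $\Sigma(x_i,1)$ on these segments then has $s>h^3$. As $Ch^{10}<c_0h^7$, item~2 of Lemma~\ref{sheets} shows that it is oriented like the three sheets. So the whole circle is flanked, contrary to Proposition~\ref{flank}. This proves the claim, and therefore $\#_\ve Y'\leq C(L/h^{10})^3$.

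By \eqref{count}, this bounds the integral over $Y\cap\{s\geq4\ve\}$, where $|A|\leq1/\ve$.

Now let $x\in Y$ with $s(x)<4\ve$. We show that $\Sigma(x,1/4)$ contains an anchor. If not, then $s<4\ve$ on all of it. Let $a(u)$ be its area in $\B(x,u)$. Lemma~\ref{bad} and \eqref{ilm} give
\[
a(u)\leq C\ve^2\big(g+(v-u)^{-2}a(v)\big)\qquad\text{if } u+50\ve\leq v\leq1/4.
\]
Apply this in $\lceil1/b\rceil$ equal steps from $1/8$ to $1/4$ and use \eqref{loc}. We obtain $a(1/8)\leq C(\ve^2g+h)$, which contradicts the monotonicity formula.

Hence $Y\cap\{s<4\ve\}$ is covered by the sets $\Sigma(e,1)\cap\B(e,3/4)$, where $e$ ranges over a maximal $\ve$-separated subset of $Y'$. Estimate \eqref{loc} finishes the proof.
\end{proof}

\section{A chord-arc estimate that improves with the scale.}\label{secchord}

We keep the notation of Section~\ref{secflank}, and we set $\theta=b/4$ and $R=h^{\theta-1}$.

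\begin{proposition}\label{step}
Suppose $B(x_0,2h^{\theta/2-1})$ is relatively compact in $M-\partial M$ and has genus at most $g$. If $\Sigma(x,1)\subset B(x,R)$ for every $x\in B(x_0,h^{\theta/2-1})$, then $\Sigma(x_0,2)\subset B(x_0,R)$.
\end{proposition}

\begin{proof}
Let $d=d_M(x_0,\cdot)$ and $B_r=B(x_0,r)$. Every radius $r$ used below is at most a universal multiple of $R$. Since $h^{\theta/2-1}/R\to\infty$ as $h\to0$, every point $x$ that we consider is controlled and satisfies $\Sigma(x,1)\subset B(x,R)$. Put $L=1/\ve$, so that $L^2\leq1/t\leq R$, and define
\[
a(r)=\sup_{p\in\R^3}\Area\big(B_r\cap\B(p,L)\cap\{s\leq100L\}\big),\qquad
m(r)=\sup_{p\in\R^3}\int_{B_r\cap\B(p,L)\cap\{s\leq L\}}|A|^2.
\]
Replacing $\B(p,L)$ by $\B(p,CL)$ changes these numbers by at most a constant factor. We will estimate each of them in terms of the other.

\begin{assertion}\label{as1}
$m(r)\leq Cg+CL^{-2}a(r+3R)+CR^{-1}m(r+3R)$.
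\end{assertion}

\begin{proof}
Let $s_1=\min\{s,1\}$. Cover $B_{r+3R}$ by balls $B(q,s_1(q)/10)$ with bounded overlap, and take a subordinate partition of unity $\{\phi_q\}$ with $|\nabla^k\phi_q|\leq Cs_1^{-k}$ for $k=1,2$. The function $\widetilde d=\sum d(q)\phi_q$ satisfies $|\widetilde d-d|\leq1$, $|\nabla\widetilde d|\leq C$ and $|\nabla^2\widetilde d|\leq C/s_1$. Composing it with a cutoff function, we get a smooth $\alpha\colon M\to[0,1]$ which equals $1$ on $B_r$, is supported in $B_{r+2R}$, and satisfies
\[
|\nabla\alpha|\leq C/R,\qquad|\nabla^2\alpha|\leq C/(Rs_1).
\]

Let $W$ be the union of those components of $M\cap\B(p,2L)$ that contain a point with $s\leq L$. A component containing a point $x$ with $s(x)>100L$ lies in $B(x,5L)$, and so $s\leq100L$ on $W$. Let $\psi$ be a standard cutoff function on $\R^3$ which equals $1$ on $\B(p,L)$ and is compactly supported in $\B(p,2L)$. Apply Lemma~\ref{gb} to the function that equals $\alpha\psi^2$ on $W$ and vanishes elsewhere. We use $h\leq1/L$ and $|A|\leq1/s_1$, and we absorb the term $C\alpha\psi|A|/L$ in the left side. This gives
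\[
\int_W|A|^2\alpha\psi^2\leq Cg+\frac C{L^2}\,a(r+3R)+\frac CR\int_{W\cap B_{r+2R}}\frac1{s_1}.
\]
By Lemma~\ref{bad}, for each integer $k\geq0$ the part of $W\cap B_{r+2R}$ where $s\leq2^{-k}$ has area at most $C4^{-k}m(r+3R)$. So the last integral is at most $Ca(r+3R)+Cm(r+3R)$.
\end{proof}

\begin{assertion}\label{as2}
$a(r)\leq CL^{3/2}\big(h^{-1}+m(r+12R)\big)$.
\end{assertion}

\begin{proof}
Write $m'=m(r+12R)$ and $\sigma=L^{3/4}$, and fix $p\in\R^3$.

\smallskip
{\it Step 1: Reduction to points whose neighbors have the same orientation.} By Lemma~\ref{bad}, the set $Z=B_{r+10R}\cap\B(p,2L)\cap\{s<\sigma\}$ has area at most $C\sigma^2m'$. Let
\[
Y=B_r\cap\B(p,L)\cap\{\sigma\leq s\leq100L\},
\]
and consider the segments associated to $(Y,\sigma,c_0h\sigma^2/100)$. Let $P$ be the set of points of $Y$ which are not exposed and whose two segments miss $Z$. By items~1 and~2 of Lemma~\ref{seg},
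\[
\Area(Y-P)+\Area(Z)\leq\frac{CL^3}{h\sigma^2}+C\sigma^2m'=CL^{3/2}(h^{-1}+m').
\]
So it suffices to prove that
\begin{equation}\label{goal}
\Area(P)\leq m'+h^{-1}.
\end{equation}
By item~4 of the same lemma, if $x\in P$, then every point of $B_{r+10R}$ on the two segments of $x$ has the same orientation as $x$.

\smallskip
{\it Step 2: A thin exceptional set.} From now on, $I^\pm(x)$ denotes the segments associated to $(Y_1,\ve,\gamma)$, where
\[
Y_1=B_{r+R}\cap\{s\geq\ve\},\qquad\gamma=c_0t/100.
\]
Let $X$ be the set of points of $Y_1$ which are exposed, or whose segments meet $B_{r+10R}\cap\{s<t\}$. Cover the latter set by the balls of radius $6t$ about a maximal $6t$-separated subset. By Lemma~\ref{bad} and item~3 of Lemma~\ref{seg}, $X$ is covered by balls $B(w,20t)$, where $w$ ranges over a finite set $F\subset Y_1$, and the number $\nu$ of points of $F$ in $\B(p,300\Lambda L)$ satisfies
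\begin{equation}\label{nu}
\nu\leq C\big(m'+(L/t)^3\big).
\end{equation}
Let $U$ be the open set of points with $s>\ve$ whose distance to $F$ is greater than $20t$.

\smallskip
{\it Step 3: Propagation in $U$.} Let $x(\tau)$ be a unit speed path in $U$ of length less than $R$, with $x(0)\in P$. It lies in $Y_1-X$. We claim that for each sign and each $\tau$ there is a point $y\in M\cap I^\pm(x(\tau))$ such that:
\begin{enumerate}
\item[(i)] $y$ has the same orientation as $x(\tau)$, and $d(y)\leq r+R+1+2\tau$;
\item[(ii)] every $z\in M$ between $x(\tau)$ and $y$ with $d(z)\leq r+9R-2\tau$ has the same orientation as $x(\tau)$.
\end{enumerate}
It is enough to find such a $y$ anywhere on the normal ray. Indeed, $x(\tau)$ is not exposed, so the end point of $I^\pm(x(\tau))$ satisfies (i), and we may replace $y$ by this end point if it comes first. In particular, Step~1 proves the claim for $\tau=0$.

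Suppose that it holds at $\tau$, and let $\tau<\tau'\leq\tau+\gamma$. Since $x(\tau)\notin X$, we have $s(y)\geq t$. Use the sheets of Lemma~\ref{sheets} at the scale $t$ about $x(\tau)$. The normal lines at $x(\tau)$ and $x(\tau')$ cross each of them at points whose intrinsic distance is at most $2(\tau'-\tau)$. So the point $y'$ where the normal line at $x(\tau')$ crosses the sheet of $y$ satisfies (i) at $\tau'$. Replace $y'$ by the end point of $I^\pm(x(\tau'))$ if that comes first.

Let $z'\in M$ lie strictly between $x(\tau')$ and $y'$, with $d(z')\leq r+9R-2\tau'$. Since $x(\tau')\notin X$, we have $s(z')\geq t$. The sheet of $z'$ lies strictly between those of $x(\tau)$ and $y$. It therefore contains a point $z$ between $x(\tau)$ and $y$ with $d(z)\leq r+9R-2\tau$. By (ii), this sheet has the same orientation as that of $x(\tau)$. This proves (ii) at $\tau'$, and hence the claim.

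Now $\Sigma(x(\tau),1)$ and $\Sigma(y,1)$ lie in $B_{r+5R}$, while (ii) applies to all points of $B_{r+7R}$. Thus, {\it if $x(\tau)$ is at distance less than $3\ve$ from an anchor, then it is flanked.}

\smallskip
{\it Step 4: The area of $P$.} Let $\delta\colon U\to[0,\infty]$ be the distance to $P\cap U$, measured along paths in $U$. Let $\eta\colon M\to[0,1]$ be a $(1/t)$-Lipschitz function which vanishes within distance $30t$ of $F$ and equals $1$ beyond distance $40t$. Define
\[
f=\eta\cdot\max\{1-\delta/R,\,0\}
\]
on $U$, and extend it by zero to $\{s>\ve\}$. Then $f$ is locally Lipschitz. Outside the balls $B(w,40t)$, $w\in F$, we have $|\nabla f|\leq1/R$, and $f=1$ on $P$. Each of these balls has area at most $Ct^2$, and the integral of $|\nabla f|$ over it is at most $Ct$.

Let $e$ be an anchor in $B_{r+R}$. By Step~3 and Proposition~\ref{flank}, $f$ vanishes somewhere on each circle $\partial B(e,u)$ with $\ve\leq u\leq2\ve$. Integrating along these circles and using the Poincar\'e inequality, we get
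\[
\int_{B(e,\ve)}f\leq C\ve\int_{B(e,2\ve)}|\nabla f|.
\]

Choose a maximal $\ve$-separated subset $P'$ of $P$, and take the paths $c_x$ of Lemma~\ref{descent} with $100L$ in place of $L$, so that $Q=100\ve^{-2}$. By Lemma~\ref{bad}, applied to the points with $s\leq9\ve$, the set of anchors within distance $200\Lambda L$ of $P$ has $\#_\ve\leq Cm'$. By \eqref{count}, $P'$ has at most $CQ^{C_1}(1+m')$ points.

Suppose that $x\in P'$ and that $c_x$ ends at an anchor. Choose at most $CL/\ve$ points $q_i$ along $c_x$, including its end points, with consecutive ones at distance at most $\ve$. The Poincar\'e inequality on the disks $B(q_i,2\ve)$ and the last displayed estimate give
\[
\int_{B(x,\ve)}f\leq C\ve\sum_i\int_{B(q_i,2\ve)}|\nabla f|\leq\frac{CL}R+CLt\,\nu(x),
\]
where $\nu(x)$ is the number of points of $F$ at distance less than $3\ve$ from $c_x$. By item~1 of Lemma~\ref{descent}, $\sum_{x\in P'}\nu(x)\leq Q^{C_1}\nu$. By item~2, at most $Q^{C_1}$ points of $P'$ have paths that do not end at an anchor. Summing over $P'$,
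\[
\Area(P)\leq Ct^2\nu+\sum_{x\in P'}\int_{B(x,\ve)}f\leq CQ^{C_1}\Big(1+\frac LR(1+m')+Lt\nu\Big).
\]
Use \eqref{nu}, $1/R\leq t$ and $Q^{C_1}t\leq C\ve^{20}$. For $h$ small, the right side is at most $m'+t^{-3}$. This proves \eqref{goal} and the assertion.
\end{proof}

We now finish the proof of the proposition. Since $L^{-1/2}=h^{2\theta}$, the two assertions give, for $h$ small,
\[
m(r)\leq Ch^{2\theta}\big(h^{-1}+m(r+15R)\big).
\]
By Corollary~\ref{crude}, $m(r)\leq h^{-2C_2}$ for all the radii under consideration. Iterating the previous inequality $\lceil2C_2/\theta\rceil$ times, we obtain
\begin{equation}\label{small}
m(2R)\leq Ch^{2\theta-1}=Ch^\theta R.
\end{equation}

Suppose that $\Sigma(x_0,2)\not\subset B_R$. Then $s\leq10$ on $\Sigma(x_0,2)$, because otherwise this surface would lie in an intrinsic ball of radius $5$. It is connected, so $d$ takes every value in $[0,R]$ on it. Hence it contains at least $R/60$ points of $\overline{B_R}$ which are $60$-separated. Lemma~\ref{bad} gives $m(2R)\geq cR$, which contradicts \eqref{small} for $h$ small.
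\end{proof}

\section{The properness of $H$-surfaces of locally finite genus.}\label{secproper}

Set $D=2\Lambda+6$. Let $M$ be a complete $1$-surface, possibly with boundary. For $g\geq0$ and $r_0\in(0,1]$, let $M(g,r_0)$ be the set of points $x$ at distance more than $D$ from $\partial M$ such that $B(y,r_0)$ has genus at most $g$ for every $y\in B(x,D)$. The induction on scales in the next proof is modeled on the weak chord-arc argument of~\cite{cm}.

\begin{theorem}\label{uniform}
There exist positive numbers $\rho_0$ and $A_0$, depending only on $g$ and $r_0$, such that:
\begin{enumerate}
\item $\Sigma(x,\rho_0)\subset B(x,1)$ for every $x\in M(g,r_0)$.
\item The area of $M(g,r_0)$ in any Euclidean ball of radius $1$ is at most $A_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call a point $y$ {\it $\rho$-good} if $\Sigma(y,\rho)\subset B(y,\rho^\theta)$. Let $\rho_k=2^{-k}\rho_0$. Choose $\rho_0$ so small that the results of Sections~\ref{secflank} and~\ref{secchord} hold for all $h\leq\rho_0$, and that $2\sum_{k\geq0}\rho_k^{\theta/2}<r_0$.

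Let $x\in M(g,r_0)$, and suppose that some $y_0\in B(x,D-2)$ is not $\rho_0$-good. Dilation by $1/\rho$ turns $M$ into a surface of mean curvature $h=\rho$. So Proposition~\ref{step} shows inductively that if $y_k$ is not $\rho_k$-good, then there is a point $y_{k+1}\in B(y_k,\rho_{k+1}^{\theta/2})$ which is not $\rho_{k+1}$-good. All these points lie in the compact set $\overline{B(y_0,1)}$, on which $s$ has a positive lower bound. Hence $\Sigma(y_k,\rho_k)\subset B(y_k,2\rho_k)$ for $k$ large, and so $y_k$ is $\rho_k$-good. This contradiction shows that every point of $B(x,D-2)$ is $\rho_0$-good, which proves item~1.

Now dilate by $L=1/\rho_0$, so that $h=\rho_0$. All points within distance $(D-2)L$ of $M(g,r_0)$ are then controlled, and $s<1/h=L$ everywhere. Corollary~\ref{crude} therefore applies to the whole of $M(g,r_0)\cap\B(p,L)$, and it gives item~2.
\end{proof}

\begin{theorem}[Properness]\label{main}
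Let $M$ be a complete $H$-surface, $H>0$, with compact, possibly empty, boundary. The following are equivalent.
\begin{enumerate}
\item $M$ is properly embedded in $\R^3$.
\item Each point of $\R^3$ has a neighborhood whose intersection with $M$ has finite genus.
\item For each bounded set $V\subset\R^3$ there exist $g$ and $r_0\in(0,1]$ such that $B(x,r_0)$ has genus at most $g$ for all $x\in M\cap V$.
\end{enumerate}
In particular, if $M$ has finite genus, then it is properly embedded.
\end{theorem}

\begin{proof}
We may assume that $H=1$. Clearly item~1 implies item~2, and a covering argument shows that item~2 implies item~3.

Assume item~3, and suppose that a divergent sequence $x_n\in M$ stays in a ball $\B(p,1)$. By completeness and the compactness of $\partial M$, we may assume that the $x_n$ are at distance more than $D+1$ from $\partial M$ and from each other. Choose $g$ and $r_0$ for $V=\B(p,D+2)$. Then $B(x_n,1)\subset M(g,r_0)$ for every $n$.

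By item~1 of Theorem~\ref{uniform}, the surfaces $\Sigma(x_n,\rho_0)$ are pairwise disjoint subsets of $M(g,r_0)\cap\B(p,2)$, and each is properly embedded in $\B(x_n,\rho_0)$. By the monotonicity formula, each has area at least $c\rho_0^2$. This contradicts item~2 of Theorem~\ref{uniform}.
\end{proof}

\begin{remark}
Item~3 holds with $g=0$ if $M$ has no boundary and has either bounded second fundamental form or positive injectivity radius. So Theorem~\ref{main} contains the properness results for $H$-surfaces in $\R^3$ recalled in the introduction.
\end{remark}

\begin{corollary}\label{cubic}
Let $M$ be a complete connected $1$-surface without boundary and of finite genus $g$. Then $M$ is properly embedded, and for all $p\in\R^3$ and $R\geq1$,
\[
\Area(M\cap\B(p,R))\leq C\big(R^3+\sqrt{gR^3}\big),\qquad\int_{M\cap\B(p,R)}|A|^2\leq C(R^3+g).
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, $M$ is proper, and so it bounds its mean convex side. Cover $\B(p,R)$ by at most $CR^3$ balls $\B(p_i,1/2)$, chosen so that the balls $\B(p_i,1)$ split into $C$ families, each of them pairwise disjoint. The genera $g_i$ of $M\cap\B(p_i,1)$ then satisfy $\sum g_i\leq Cg$. Apply Theorem~\ref{local} in each of these balls, sum the estimates, and use the Cauchy--Schwarz inequality.
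\end{proof}

\begin{thebibliography}{99}

\bibitem{al} W. K. Allard. On the first variation of a varifold. {\it Ann. of Math.}, 95:417--491, 1972.

\bibitem{amt} S. Aryan, A. D. McWeeney and G. Tinaglia. Calabi--Yau conjecture for minimal hypersurfaces in $\R^4$ with bounded geometry. arXiv:2608.04364.

\bibitem{cs} H. I. Choi and R. Schoen. The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature. {\it Invent. Math.}, 81:387--394, 1985.

\bibitem{cm} T. H. Colding and W. P. Minicozzi II. The Calabi--Yau conjectures for embedded surfaces. {\it Ann. of Math.}, 167:211--243, 2008.

\bibitem{il} T. Ilmanen. Singularities of mean curvature flow of surfaces. Preprint, 1995.

\bibitem{mpr} W. H. Meeks III, J. P\'erez and A. Ros. The embedded Calabi--Yau conjecture for finite genus. {\it Duke Math. J.}, 170, 2021.

\bibitem{mpt} W. H. Meeks III, J. P\'erez and G. Tinaglia. Constant mean curvature surfaces. {\it Surveys in Differential Geometry}, 21, 2016.

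\bibitem{mr} W. H. Meeks III and H. Rosenberg. Maximum principles at infinity. {\it J. Differential Geom.}, 79:141--165, 2008.

\bibitem{mt} W. H. Meeks III and G. Tinaglia. Existence of regular neighborhoods for $H$-surfaces. {\it Illinois J. Math.}, 55, 2011.

\bibitem{mt4} W. H. Meeks III and G. Tinaglia. Triply periodic constant mean curvature surfaces. {\it Adv. Math.}, 335, 2018.

\bibitem{mt2} W. H. Meeks III and G. Tinaglia. Curvature estimates for constant mean curvature surfaces. {\it Duke Math. J.}, 168, 2019.

\bibitem{mt3} W. H. Meeks III and G. Tinaglia. Geometry of constant mean curvature surfaces in $\R^3$. {\it J. Eur. Math. Soc.}, 2025.

\bibitem{rr} A. Ros and H. Rosenberg. Properly embedded surfaces with constant mean curvature. {\it Amer. J. Math.}, 132:1429--1443, 2010.

\bibitem{rst} H. Rosenberg, R. Souam and E. Toubiana. General curvature estimates for stable $H$-surfaces in 3-manifolds and applications. {\it J. Differential Geom.}, 84:623--648, 2010.

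\end{thebibliography}

\end{document}
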